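\documentclass[10pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\newtheorem*{theonn}{Theorem}
\theoremstyle{definition}
\newtheorem{exe}[theo]{Example}
\numberwithin{equation}{section}

\newcommand{\Rb}{\mathbb{R}}
\newcommand{\Cb}{\mathbb{C}}
\newcommand{\Zb}{\mathbb{Z}}
\newcommand{\Hb}{\mathbb{H}}
\newcommand{\Or}{\mathrm{O}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\EO}{\mathrm{EO}}
\newcommand{\GW}{\mathrm{GW}}
\newcommand{\KO}{\mathrm{KO}}
\newcommand{\Hr}{\mathrm{H}}
\newcommand{\et}{\textup{\'et}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Coker}{Coker}
\renewcommand{\Im}{\operatorname{Im}}

\title[Symmetric forms on real affine varieties]{An Oka principle for symmetric bilinear forms on real affine varieties}
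\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that isometric embeddings of symmetric bilinear bundles on a smooth real affine variety with compact real locus are governed by topology, in a range that depends only on the dimension. We deduce the classification of positive definite bundles of large rank in terms of the Grothendieck--Witt group and of the real $\mathrm{K}$-theory of the real locus. We also prove a cancellation theorem in a range that is linear in the dimension. The main tool is a strong approximation theorem for definite orthogonal groups.
\end{abstract}

\maketitle

\section{Introduction}

In this article, $X=\Spec A$ is a reduced affine scheme of finite type over $\Rb$, of dimension $d$, and $T=X(\Rb)$ is its real locus. A \emph{space} on $X$ is a finitely generated projective $A$-module with a nondegenerate symmetric bilinear form. A space $V$ induces a topological bundle $V_T$ on $T$ with such a form. We write $p(V)$ for its positive index of inertia, a locally constant function on $T$. The Grothendieck--Witt group $\GW(X)$ and the Witt group record spaces up to stabilisation. In low dimension, Witt groups of real varieties are now well understood in terms of the topology of $T$ and of \'etale cohomology, by work going from Knebusch and Sujatha \cite{Suj} to the recent article of Lerbet \cite{Ler}.

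One reason to compute these groups is to classify the bundles themselves, as Barge and Ojanguren \cite{BO} did for orientable rank $2$ bundles on surfaces. This requires a stability theorem. The classical ones, due to Roy \cite{Roy} and others (see \cite[Chapter VI]{Knus}), apply to spaces that contain more than $d$ hyperbolic planes, so they exclude definite spaces. No general statement can hold for the latter: on the affine plane there are indecomposable positive definite spaces of arbitrarily large rank \cite{OPS}.

Now suppose that $T$ is compact. We show that there is then a stable range in which the only obstructions are topological. Set $\nu(d)=2^{d+9}(d+1)^2$.

\begin{theonn}[Theorem \ref{theo:oka}]
Assume that $X$ is smooth and $T$ is compact. Let $U$ and $V$ be spaces on $X$ with $\rk V-\rk U\geq\nu(d)$ and $p(V)-p(U)\geq\nu(d)$.
\begin{enumerate}
\item Every continuous isometric embedding $U_T\to V_T$ is a uniform limit of algebraic isometric embeddings $U\to V$.
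\item Two algebraic isometric embeddings $U\to V$ that are homotopic through continuous isometric embeddings differ by an algebraic isometry of $V$.
\end{enumerate}
\end{theonn}

For instance, a positive definite space of large rank represents $1$, and a space with large $p$ splits off a hyperbolic plane as soon as it does so over $T$. The bound $\nu(d)$ cannot be replaced by a number smaller than $2^{d-1}$ (Example \ref{exe:optimal}), so it is optimal up to a polynomial factor. The theorem is a geometric analogue of the local--global principle of Hsia, Kitaoka and Kneser \cite{HKK} for definite lattices. It concerns polynomial maps: in the approximation theorems of Bochnak and Kucharz \cite{BK} for homogeneous spaces, denominators without real zeros are allowed.

The theorem gives a complete classification of definite spaces of large rank. Let $I_k$ be the space $\langle1,\dots,1\rangle$ of rank $k$ and let $J_k=I_k\perp(-I_k)$. The negative diagonal block of an isometry of $J_k$ is invertible on $T$. Its homotopy class defines a homomorphism
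\[\theta\colon\bigcup_k\Or(J_k)\to[T,\Or(\infty)]=\KO^{-1}(T).\]

\begin{theonn}[Theorem \ref{theo:definite}]
Assume that $X$ is smooth and $T$ is compact. A class in $\GW(X)$ of rank $n\geq\nu(d)$ is represented by a positive definite space if and only if its negative part vanishes in $\KO(T)$. The isometry classes of the spaces that represent it are then in bijection with $\Coker\theta$.
\end{theonn}

The group $\Coker\theta$ is nontrivial already for surfaces, where it is related to the image of the signature studied in \cite[\S5.3]{Ler} (Example \ref{exe:surface}). Hyperbolic planes therefore cannot always be cancelled, however large the rank. Copies of $I_1$ can be, in a much better range and without smoothness.

\begin{theonn}[Theorem \ref{theo:cancel}]
Assume that $T$ is compact and that $V$ contains $I_{168(d+1)}$. If $V\perp I_1\simeq W\perp I_1$, then $V\simeq W$.
\end{theonn}

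A linear range is the best possible, as the tangent bundles of even-dimensional spheres show. We have not tried to optimise the constants.

Our strategy is borrowed from the arithmetic theory of Eichler and Kneser \cite{Kne}. We first solve a problem with a denominator $\tau$ that has no real zero. A definite form of large rank becomes isotropic along the divisor of $\tau$, so we can remove the denominator locally by Eichler transformations. We then approximate these by global isometries (Proposition \ref{prop:SA}). This step needs a bound, depending only on $d$, for the number of squares in Schm\"udgen's theorem \cite{Sch}. We know of no published bound, so we prove one as an auxiliary result. To reach a linear range we also have to replace the exponential bounds of Pfister and Mah\'e \cite{Mahe} on levels by linear ones.

\subsubsection*{Contents}
Section \ref{section:prelim} fixes notation and gathers general lemmas. Section \ref{section:squares} deals with sums of squares with denominators. Strong approximation is proved in Section \ref{section:SA}, and the three theorems above in Section \ref{section:embeddings}.

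\section{Preliminaries}\label{section:prelim}

\subsection{Notation}
All rings are commutative $\Rb$-algebras. A ring has \emph{dimension $\leq d$} if its finitely generated subalgebras have Krull dimension $\leq d$. This property passes to quotients, localisations and henselisations. A ring is \emph{nonreal} if $-1$ is a sum of squares in it. We write $\Sigma_N(R)$ for the set of sums of $N$ squares in $R$.

On a space we write $x\cdot y$ for the form and $q(x)=x\cdot x$. If $q(v)$ is invertible, $r_v$ is the reflection in $v$. A vector $x\in V$ is \emph{unimodular} if $x\cdot V$ is the unit ideal. A \emph{hyperbolic pair} $(y,y')$ satisfies $q(y)=q(y')=0$ and $y\cdot y'=1$; it spans a hyperbolic plane $\Hb$.

A \emph{compact algebra} is a reduced finitely generated algebra with compact (possibly empty) real locus, or a localisation of such an algebra at elements without real zeros. An element is \emph{positive} if it is $>0$ at every real point. By the Stone--Weierstrass theorem, the elements of a finitely generated projective module are dense in the continuous sections of the associated bundle. We use this without comment.

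\subsection{Results from the literature}
We use the basic theory of quadratic forms over fields \cite{Lam}, in particular the following facts. Nonzero sums of $2^k$ squares form a group. If a field has level $s$, then $I_{2s}$ is hyperbolic. A form whose signatures all vanish is torsion. For a finite extension $\kappa/K$ and a form $\varphi$ over $K$, the norm of a similarity factor of $\varphi_\kappa$ is a similarity factor of $\varphi$ (Scharlau's norm principle). We need three further results.
\begin{enumerate}
\item[(S)] A positive element of a compact algebra is a sum of squares \cite{Sch}. A finitely generated algebra without real points is nonreal (real Nullstellensatz).
\item[(EL)] Over a field of transcendence degree $\leq d$ over $\Rb$, an anisotropic torsion form has dimension $\leq2^{d+2}$ (\cite{EL}, \cite[Chapter 8]{Pfi}).
\item[(PP)] Let $R$ be a regular semilocal domain containing $\Rb$. If a space over $R$ represents $1$ over the fraction field, then it represents $1$ over $R$ \cite{PP}.
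\end{enumerate}

\subsection{Henselisation}
Let $\tau$ be a nonzerodivisor in a noetherian ring $R$. We denote by $R^h$ the henselisation of $R$ along $\tau$ and set $R^\sharp=R^h[1/\tau]$, with the topology in which the $\tau^kR^h$ form a basis of neighbourhoods of $0$. We use the same superscripts for scalar extension of spaces. Since $R^h/\tau^k=R/\tau^k$, the ring $R[1/\tau]$ has dense image in $R^\sharp$, and an element of $R[1/\tau]$ whose image lies in $R^h$ belongs to $R$.

Hyperbolic pairs lift from $R/\tau$ to $R^h$, and also along nilpotent ideals. Indeed, if $(x,z)$ is any lift, Hensel's lemma gives $\lambda$ in the ideal such that $y=x+\lambda z$ is isotropic, and a suitable combination of $y$ and $z$ completes the pair. By induction, orthogonal summands $\Hb^r$ lift.

\subsection{Eichler transformations}
If $q(y)=y\cdot b=0$, the formula
\[E_{y,b}(x)=x+(x\cdot b)y-(x\cdot y)b-\tfrac12q(b)(x\cdot y)y\]
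defines an isometry. It is additive in $b$, and $gE_{y,b}g^{-1}=E_{gy,gb}$. If $q(e)=1$ and $e\cdot y=0$, then
\begin{equation}\label{eq:reflections}
E_{y,2\lambda e}=r_{e+\lambda y}\,r_e.
\end{equation}
Given a hyperbolic pair $(y,y')$ in $V$, we let $\EO(V)$ be the group generated by the $E_{y,b}$ and $E_{y',b}$ with $b$ orthogonal to $y$ and $y'$. The next lemma is a version of the classical transitivity theorem. We include a proof.

\begin{lem}\label{lem:eichler}
Let $R$ have dimension $\leq d$. Let $V=\Hb^{d+2}\perp W$ be a space over $R$, with hyperbolic pairs $(y,y'),(y_1,y_1'),\dots,(y_{d+1},y'_{d+1})$. Every unimodular $x\in V$ can be moved to $y+\frac12q(x)y'$ by an element of $\EO(V)$.
\end{lem}

\begin{proof}
The coordinates of $x$ along $\Hb^{d+2}$ generate a subalgebra $R_0$ and define a map $\bar x$ from the complex points of $R_0$ to $\Cb^{2d+4}$. The orbit of a nonzero vector under the complex special orthogonal group has dimension $2d+3$, and meets the orthogonal of $y_1,\dots,y_{d+1}$ in codimension $\geq d+1$. As $\dim R_0\leq d$, for general $g$ in this group no nonzero vector $g\bar x(P)$ is orthogonal to all the $y_i$. The transformations $E_{y,b}$ and $E_{y',b}$ of $\Hb^{d+2}$ with real coefficients generate a Zariski dense subgroup, because the $y\wedge b$ and $y'\wedge b$ generate the Lie algebra. By the Nullstellensatz, we may thus assume that all coordinates of $x$ along $\Hb^{d+2}$ are nilpotent modulo the ideal $\mathfrak a=(x\cdot y_1,\dots,x\cdot y_{d+1})$.

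Since $x$ is unimodular, there is $b_0\in W$ with $x\cdot b_0\equiv1$ modulo $\mathfrak a$. Take $b=\lambda b_0+l$ with $l$ in the span of the $y_i$. Then
\[E_{y,b}(x)\cdot y'=x\cdot y'+\lambda\,(x\cdot b_0)-\tfrac12\lambda^2q(b_0)(x\cdot y)+x\cdot l.\]
Hensel's lemma for a nilpotent ideal gives $\lambda$ such that this is $1$ modulo $\mathfrak a$. We then choose $l$ so that it equals $1$. Now $E_{y,b}(x)=y+\beta y'+w$ with $w$ orthogonal to $y$ and $y'$, and $E_{y',w}$ sends this vector to $y+\frac12q(x)y'$.
\end{proof}

\subsection{Tori}
Let $R_1=\Rb[c,s]/(c^2+s^2-1)$ and $R_n=R_1^{\otimes n}$. Let $S_n$ be the localisation of $R_n$ at the positive elements and $K_n$ its fraction field. All maximal ideals of $S_n$ are real points. A pair $(a,b)$ with $a^2+b^2$ invertible defines a point of the circle,
\begin{equation}\label{eq:circle}
(c,s)=\Bigl(\frac{b^2-a^2}{a^2+b^2},\frac{2ab}{a^2+b^2}\Bigr).
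\end{equation}
Using the pair $(t,1)$ on the last factor, we have $K_n=K_{n-1}(t)$. Every positive element $f$ of $B_n=S_{n-1}\otimes R_1$ can be written
\begin{equation}\label{eq:monic}
f=aF(t)/(1+t^2)^m,
\end{equation}
where $m$ is even, $a\in S_{n-1}$ is positive, and $F\in S_{n-1}[t]$ is monic of degree $2m$ and has no real root at any real point of $S_{n-1}$.

\begin{lem}\label{lem:coordinates}
Assume that $T$ is compact. There are $2d+1$ pairs $(a_j,b_j)$ in $A$, with $a_j^2+b_j^2$ a positive nonzerodivisor, having the following property. Let $\tau\in A$ be a positive nonzerodivisor. Let $B\subseteq A[1/\tau]$ be a finitely generated subalgebra that contains, for each $j$, either $a_j$ and $b_j$ or the two elements attached to them by \eqref{eq:circle}. Then every real point of $B$ comes from $T$.
\end{lem}

\begin{proof}
By (S), we can choose generators of $A$ whose squares add up to a constant. The corresponding projective closure $\overline X$ has no real point at infinity. For a nonreal point $P$ of projective space, $\Im(a(P)\overline{b(P)})$ is a nonzero bilinear function of the real linear forms $a,b$. The set $\overline X(\Cb)\setminus T$ has real dimension $\leq2d$. Hence for $2d+1$ pairs $(a_j,b_j)$ outside a semialgebraic set of positive codimension, each point of this set satisfies $\Im(a_j\overline{b_j})\neq0$ for some $j$. We choose such pairs with $b_j$ close to the homogenising coordinate and $a_j^2+b_j^2$ nonzero on every component of $X$.

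A real point of $B$ is a limit of images of points $P_k\in X(\Cb)$ at which $\tau\neq0$. We may assume that $P_k$ tends to some $P\in\overline X(\Cb)$. By the hypothesis on $B$, the quantity $\Im(a_j\overline{b_j})/(1+|a_j|^2+|b_j|^2)$ tends to $0$ along $(P_k)$ for every $j$. So $P\in T$, and $P$ maps to the given point.
\end{proof}

\section{Sums of squares with denominators}\label{section:squares}

\subsection{Function fields}

\begin{prop}\label{prop:field}
For $n\geq1$, every positive element $f$ of $S_n$ lies in $\Sigma_{2n}(K_n)$.
\end{prop}

\begin{proof}
The case $n=1$ is classical, so let $n\geq2$. Up to squares, $f=aF$ as in \eqref{eq:monic}. Monic factors of $F$ have coefficients in the normal ring $S_{n-1}$, so we may assume that $F$ is squarefree, of degree $2m$ say. Consider the pairs $(\Theta,\alpha)$, where $\Theta$ is a set of $m$ roots of $F$ and $\alpha^2=a$. For such a pair, put $g=\prod_{z\in\Theta}(t-z)$, $h=F/g$ and
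\[e=\alpha+\frac1{2i}\Bigl(\sum_{z\in\Theta}z-\sum_{z\notin\Theta}z\Bigr),\qquad u=\frac{\alpha(g+h)}2,\qquad v=\frac{\alpha(g-h)}{2i}.\]
Then $f=u^2+v^2$. By symmetry, the polynomial $\Phi(Z)=\prod_{(\Theta,\alpha)}(Z-e)$ has coefficients in $S_{n-1}$.

At a real point of $S_{n-1}$, the real part of $e$ is $\alpha+\sum_{z\in\Theta}\Im z$. It is maximal for exactly one pair, for which $\alpha>0$ and $\Theta$ consists of the roots in the upper half-plane. The largest and second largest real parts of the roots of $\Phi$ are thus distinct continuous functions on the real torus. Choose $\lambda\in R_{n-1}$ strictly between them. Then $\sigma=-\Phi(\lambda)$ is positive.

Let $\gamma$ in the absolute Galois group of $K_{n-1}$ send $(\Theta,\alpha)$ to $(\gamma\Theta,\gamma\alpha)$ if $\gamma(i)=i$, and to $((\gamma\Theta)^c,\gamma\alpha)$ otherwise. The elements $e,u,v$ are equivariant for this action. If $\kappa$ is the fixed field of the stabiliser of a pair, the form $\varphi=\langle1,1,-f,-f\rangle$ is therefore hyperbolic over $\kappa(t)$. By the norm principle, $N_{\kappa/K_{n-1}}(\lambda-e)$ is a similarity factor of $\varphi$ over $K_n$. The product of these norms over the orbits is $-\sigma$. Hence $\varphi\perp\sigma\varphi$ is hyperbolic, and its subform $\langle1,1,\sigma,\sigma,-f\rangle$ is isotropic. Thus $f\in\Sigma_2(K_n)+\sigma\Sigma_2(K_n)$. By induction $\sigma\in\Sigma_{2n-2}(K_n)$, and the two-square identity completes the proof.
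\end{proof}

\begin{cor}\label{cor:level}
A nonreal finitely generated field extension $K$ of $\Rb$ of transcendence degree $\leq d$ has level $\leq4d+2$.
\end{cor}

\begin{proof}
Apply Lemma \ref{lem:coordinates} to a nonreal affine model of $K$. The pairs $(a_j,b_j)$ define a homomorphism $R_{2d+1}\to K$ whose kernel $\mathfrak p$ has no real zero. So there is $g\in\mathfrak p$ with $g-1$ positive. Write $g-1=x_1^2+\dots+x_{4d+2}^2$ in $K_{2d+1}$. The regular local ring at $\mathfrak p$ is dominated by a valuation ring with the same residue field. If the $x_j$ lie in this valuation ring, we reduce the relation. If not, we first divide it by the square of an $x_j$ of least valuation.
\end{proof}

\subsection{Nonreal rings}

\begin{prop}\label{prop:split}
Let $R$ be a finitely generated algebra of dimension $\leq d$. If a space $V$ over $R$ has Witt index $\geq d+1+r$ over every residue field of $R$, then $V$ contains $\Hb^r$.
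\end{prop}

\begin{proof}
It suffices to treat $r=1$, and we may assume that $R$ is reduced. There is a nonzerodivisor $\tau$ such that $V[1/\tau]$ contains $\Hb^{d+2}$, with first pair $(y,y')$. By induction on the dimension, $V/\tau V$ contains $\Hb$, so $V^h$ contains a unimodular isotropic vector $x$. Lemma \ref{lem:eichler} gives $g\in\EO(V^\sharp)$ with $gy=x$. Approximating the vectors $b$ in the factors of $g$, we obtain $\gamma\in\EO(V[1/\tau])$ with $\gamma y\in x+\tau V^h$. Then $\gamma y$ lies in $V$. It is isotropic, and it is unimodular both over $R[1/\tau]$ and modulo $\tau$. So it belongs to a hyperbolic pair.
\end{proof}

\begin{cor}\label{cor:nonreal}
Over a nonreal ring of dimension $\leq d$, the space $I_{6d+2r+4}$ contains $\Hb^r$. In particular, $-1$ is a sum of $6d+6$ squares.
\end{cor}

\begin{proof}
Pass to a finitely generated nonreal subalgebra. By Corollary \ref{cor:level}, the anisotropic part of any $I_M$ over a residue field has dimension $\leq4d+2$. Apply Proposition \ref{prop:split}.
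\end{proof}

\subsection{Regular functions on tori}

\begin{lem}\label{lem:regular}
Every positive element $f$ of $S_n$ lies in $\Sigma_{12n+12}(S_n)$.
\end{lem}

\begin{proof}
The ring $S_n[\sqrt{-f}]$ is nonreal. Corollary \ref{cor:nonreal} gives $a,b\in S_n^{6n+6}$ with $fq(b)=1+q(a)$. Let $M\leq12n+12$ be the least power of $2$ greater than $6n+6$, and pad $(1,a)$ and $b$ with zeros to length $M$. The continuous unit vector $b/|b|$ is nowhere equal to $\delta=M^{-1/2}(1,\dots,1)$. Reflecting $b$ in an approximation of $b/|b|-\delta$, we may assume that all coordinates of $b$ are positive.

Pfister's construction now gives a matrix $C$ of size $M$ over $S_n$ with ${}^tCC=q(b)$. Indeed, suppose that $C_1$ and $C_2$ are such matrices for the two halves $b_1,b_2$ of $b$. Since $q(b_1)$ and $q(b_2)$ are units, we may take
\[C=\begin{pmatrix}C_1&C_2\\C_2&-q(b_2)^{-1}C_2\,{}^tC_1C_2\end{pmatrix}.\]
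Then $f=q\bigl(C(1,a)/q(b)\bigr)$.
\end{proof}

The next lemma is a version with parameters of the Birkhoff factorisation, or of Harder's theorem on anisotropic spaces over the affine line.

\begin{lem}\label{lem:birkhoff}
Let $P=S_{n-1}[t]$, let $\tau\in P$ be monic of positive degree, and henselise along $\tau$. Then $\Or_N(P^\sharp)=\Or_N(P[1/\tau])\,\Or_N(P^h)$.
\end{lem}

\begin{proof}
Let $P_-\subseteq P[1/\tau]$ be the module of fractions of negative degree in $t$. It is closed under multiplication, and $P^\sharp=P_-\oplus P^h$. Let $g\in\Or_N(P^\sharp)$. Set $\Lambda_0=(P^h)^N$ and $\Lambda=g\Lambda_0$, and choose $k$ with $\tau^k\Lambda_0\subseteq\Lambda\subseteq\tau^{-k}\Lambda_0$.

We claim that $P_-^N+\Lambda=(P^\sharp)^N$. The cokernel is a quotient of $\Lambda_0/\tau^k\Lambda_0$, hence is finite over $S_{n-1}$. By Nakayama's lemma we may replace $S_{n-1}$ by $\Rb$. If $v\in P_-^N\cap\Lambda$, then $q(v)\in P_-\cap P^h=0$, so $v=0$ because $\Rb(t)$ is a real field. As $\det g$ is a unit of $P^h$, the image of $\Lambda$ in $\tau^{-k}\Lambda_0/\tau^k\Lambda_0$ has half the dimension of this vector space. So does $P_-^N\cap\tau^{-k}\Lambda_0$. The two are therefore complementary, which proves the claim.

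By the claim, there are vectors $v_j\in\Lambda$ congruent to the basis vectors modulo $P_-^N$. Then $v_j\cdot v_l-\delta_{jl}\in P_-\cap P^h=0$. So the $v_j$ are the columns of some $\gamma\in\Or_N(P[1/\tau])$, and $g^{-1}\gamma\in\Or_N(P^h)$.
\end{proof}

\begin{prop}\label{prop:onevariable}
Every positive element $f$ of $B_n$ lies in $\Sigma_{12n+13}(B_n)$.
\end{prop}

\begin{proof}
Write $f$ as in \eqref{eq:monic} and set $N=12n+13$. Apply Lemma \ref{lem:regular} to $f-\varepsilon$ for small $\varepsilon>0$, append the coordinate $\sqrt\varepsilon$ and multiply by $(1+t^2)^{m/2}$. This gives a unimodular $x\in P[1/\tau]^N$ with $q(x)=aF$, where $\tau$ is monic, divisible by $1+t^2$ and without real zeros. The ring $P/\tau$ is nonreal, so $I_N$ contains $\Hb^{n+2}$ over $P^h$ by Corollary \ref{cor:nonreal}. By Lemma \ref{lem:eichler}, we have $x\in g(P^h)^N$ for some $g\in\Or_N(P^\sharp)$. By Lemma \ref{lem:birkhoff}, we may take $g$ in $\Or_N(P[1/\tau])$. Then $x'=g^{-1}x$ lies in $P^N$ and $q(x')=aF$. Leading terms of squares cannot cancel, so $\deg x'\leq m$. Thus $x'/(1+t^2)^{m/2}\in B_n^N$.
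\end{proof}

\section{Strong approximation}\label{section:SA}

\begin{prop}\label{prop:SA}
Let $B$ be a compact algebra and let $R=B\otimes R_m$ have dimension $\leq d$. Let $\tau_0\in B$ be a positive nonzerodivisor. Assume that every positive element of $B$ lies in $\Sigma_L(B[1/\tau_0])$, where $L\geq2d$. Let $V=V'\perp I_N$ be a space over $R[1/\tau_0]$, with $N\geq L+12d+16$ and with $V'=0$ if $m>0$.

Then there are a positive nonzerodivisor $\tau\in\tau_0B$ and a summand $\Hb^{d+2}$ of $I_N$ over the henselisation $R^h$ along $\tau$ with the following property. Every element of $\EO(V^\sharp)$ is a limit of elements of $\Or(V[1/\tau])$ that tend uniformly to the identity on the real locus of $R$.
\end{prop}

\begin{proof}
Set $s=6d+6$. By Corollary \ref{cor:nonreal}, there is $\xi\in B^s$ such that $\tau=1+q(\xi)$ is divisible by $\tau_0$. Adding a general real multiple of $\tau_0$ to one coordinate of $\xi$ makes $\tau$ a nonzerodivisor. Choose $C>1$ with $C-\tau$ positive.

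\emph{Step 1. If $g\in\Rb[t]$ is $>0$ on $[1,C]$, then $g(\tau)\in\Sigma_{L+s+2}(B)$.} By hypothesis, there is $k$ such that $h=t^{2k}(C^2-t^2)$ satisfies $h(\tau)\in\Sigma_L(B)$. By Weierstrass' theorem, there is a polynomial $p$ such that $g_1=g-p^2(t-1)$ is $>0$ on $[-C,C]$, hence on $[-C',C']$ for some $C'>C$. If $C<C''<C'$ and $j$ is large, then $g_1-(t/C'')^{2j}h$ is $>0$ on $\Rb$, so it is a sum of two squares. Evaluating at $\tau$ proves the claim.

\emph{Step 2. Notation.} Let $G$ be the set of elements of $\Or(V^\sharp)$ that are limits as in the statement. It is a closed subgroup, normalised by $\Or(V[1/\tau])$. Place $\xi$ in $s$ of the coordinates of $I_N$. Let $e_0$ be a further basis vector, and let $Y$ be the set of these $s+1$ coordinates. With $\zeta=(1-\tau)^{-1/2}\in R^h$, the vectors
\[y=e_0+\zeta\xi,\qquad y'=\tfrac12(e_0-\zeta\xi)\]
form a hyperbolic pair. At least $8d+6$ coordinates lie outside $Y$, so Corollary \ref{cor:nonreal} provides $d+1$ further hyperbolic pairs. We define $\EO(V^\sharp)$ using $(y,y')$. Changing the sign of $\zeta$ turns $y$ into $2y'$, so it suffices to show that $E_{y,b}\in G$ for all $b$ orthogonal to $y$ and $y'$.

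\emph{Step 3. If $e$ is a basis vector outside $Y$ and $\lambda\in\Rb[t^{\pm1}]$, then $E_{y,2\lambda(\tau)e}\in G$.} Fix $j\geq1$ and $\eta>0$. Choose $p_1,p_2,p_3\in\Rb[t^{\pm1}]$ congruent to $1$, $\lambda$ and $\lambda(1-t)^{-1/2}$ modulo $t^J$, with $J\geq j$ so large that
\[1-p_1^2-p_2^2-(t-1)p_3^2=t^{2j}g,\qquad g\in\Rb[t].\]
After adding multiples of $t^J$, we may assume that $(p_1,p_2,p_3)$ is as close as we wish to $(1-\eta,0,0)$ on $[1,C]$. Then $g>0$ on this interval. By Step 1, $g(\tau)=q(w)$ for a vector $w\in B^N$ that is supported outside $Y$ and orthogonal to $e$; there is room for it because $N\geq L+2s+4$. The vector
\[v=p_1(\tau)e+p_2(\tau)e_0+p_3(\tau)\xi+\tau^jw\]
satisfies $q(v)=1$. As $j\to\infty$ and $\eta\to0$, it tends to $e+\lambda(\tau)y$ in $V^\sharp$ and to $e$ on the real locus. By \eqref{eq:reflections}, the isometries $r_vr_e$ are the required approximations.

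\emph{Step 4. If the coordinates of $b$ in $Y$ vanish, then $E_{y,b}\in G$.} Let $u\in V[1/\tau]$ be supported outside $Y$, with $q(u)=1$ and $u\cdot e=0$. The reflection $r_{e-u}$ fixes $y$ and sends $e$ to $u$, so $E_{y,\lambda u}\in G$ for $\lambda\in\Rb$. Now let $e'\neq e$ be a basis vector outside $Y$. Let $b\in V'[1/\tau]\perp R[1/\tau]e'$ satisfy $1-q(b)\in\Sigma_{L+1}(R[1/\tau])$. Then $b$ is the average of two vectors $u=b\pm w$ as above, so $E_{y,\lambda b}\in G$.

These $b$ span $V'[1/\tau]\perp R[1/\tau]e'$ over $\Rb$. If $m=0$, a small multiple of any vector qualifies. If $m>0$, so do the vectors $a\cos(\phi)e'$ and $a\sin(\phi)e'$, where $a\in B[1/\tau]$ is small and $\phi$ is an integral combination of the angles on the torus. The claim follows by additivity and density.

\emph{Step 5. If $b$ is supported in $Y$ and orthogonal to $y$ and $y'$, then $E_{y,b}\in G$.} A permutation of the coordinates carries $(y,y')$ to a pair $(z,z')$ supported on a set disjoint from $Y$. By Step 4 for this pair, $E_{z',b}\in G$. This isometry fixes $y$ and sends $z$ to $z-b-\frac12q(b)z'$. Conjugating $E_{y,z}$ by it, we find that $E_{y,\,z-b-q(b)z'/2}\in G$. By Step 4 and additivity, $E_{y,b}\in G$.
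\end{proof}

\begin{cor}\label{cor:removal}
In Proposition \ref{prop:SA}, let $x\in R[1/\tau_0]^N$ be unimodular with $q(x)\in R$. Then there is a unimodular $x'\in R^N$ with $q(x')=q(x)$.
\end{cor}

\begin{proof}
By Lemma \ref{lem:eichler} and Proposition \ref{prop:SA}, there is $\gamma\in\Or_N(R[1/\tau])$ with $\gamma x\equiv y+\frac12q(x)y'$ modulo $\tau(R^h)^N$. Take $x'=\gamma x$.
\end{proof}

We can now verify the hypothesis of Proposition \ref{prop:SA} for $A$ itself.

\begin{prop}\label{prop:squares}
If $T$ is compact, every positive element $f$ of $A$ lies in $\Sigma_{156d+141}(A)$.
\end{prop}

\begin{proof}
We first show that a positive $f\in R_n$ lies in $\Sigma_N(R_n)$ with $N=24n+29$. Set $A_j=B_j\otimes R_{n-j}$, so that $A_n=B_n$ and $A_1=R_n$. Applying Proposition \ref{prop:onevariable} to $f-\varepsilon$ and appending $\sqrt\varepsilon$, we get a unimodular $x\in A_n^N$ with $q(x)=f$. Suppose that we have such a vector over $A_{j+1}$. It is defined and unimodular over $A_j[1/\tau_0]$ for some positive $\tau_0\in R_j$. By Proposition \ref{prop:onevariable}, Corollary \ref{cor:removal} applies with $B=B_j$, $d=n$ and $L=12n+13$. It gives such a vector over $A_j$, and we conclude by descending induction.

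In general, let $B\subseteq A$ be generated by $f$ and the elements $a_j,b_j$ of Lemma \ref{lem:coordinates}. Call these generators $h_1,\dots,h_{4d+3}$. By that lemma, $B$ is a compact algebra and $f$ is positive in $B$. Choose nonzero real numbers $\kappa_l$ such that $\pi=\prod(h_l^2+\kappa_l^2)$ is a nonzerodivisor in $A$, and set $\tau_0=\pi\prod(a_j^2+b_j^2)$. Through \eqref{eq:circle}, the pairs $(h_l,\kappa_l)$ and $(a_j,b_j)$ define a homomorphism $R_{6d+4}\to B[1/\tau_0]$. Let $B'$ be its image. By Lemma \ref{lem:coordinates} again, the real points of $B'$ come from $T$.

Let $g\in B$ be positive. Since $B'$ contains $1/(h_l^2+\kappa_l^2)$ and $h_l/(h_l^2+\kappa_l^2)$, it contains $g/\pi^{2k}$ for large $k$, and this is a positive element of $B'$. It has a positive lift to $R_{6d+4}$: add to any lift a large multiple of the sum of the squares of generators of the kernel. By the case of tori, $g\in\Sigma_L(B[1/\tau_0])$ with $L=144d+125$. Thus $B$ satisfies the hypothesis of Proposition \ref{prop:SA}. Taking $g=f-\varepsilon$ and appending $\sqrt\varepsilon$, we conclude by Corollary \ref{cor:removal} with $m=0$.
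\end{proof}

\section{Isometric embeddings}\label{section:embeddings}

From now on $T$ is compact. It is a finite complex of dimension $\leq d$. We set $L=156d+141$ and $N=168(d+1)$, and we call a space on $X$ \emph{large} if it contains $I_N$. By Proposition \ref{prop:squares}, Proposition \ref{prop:SA} applies to $B=R=A$ with these values, for every positive nonzerodivisor $\tau_0$.

\subsection{Vectors of norm $\pm1$}
Let $c\in\{1,-1\}$.

\begin{lem}\label{lem:existence}
Let $V$ be large. Every continuous section $\sigma$ of $V_T$ with $q(\sigma)=c$ is a uniform limit of vectors $v\in V$ with $q(v)=c$. Moreover, every continuous map $T\to\Or(N)$ that is homotopic to a constant is a uniform limit of elements of $\Or_N(A)$.
\end{lem}

\begin{proof}
Suppose first that $L$ of the coordinates of $\sigma$ along $I_N$ vanish. Approximate $(1-c\eta)\sigma$, for small $\eta>0$, by a vector $v_1\in V$ with the same property. Then $c-q(v_1)$ is positive and small. By Proposition \ref{prop:squares}, it equals $q(w)$ for a vector $w$ supported on those $L$ coordinates. Take $v=v_1+w$.

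A map $T\to\SO(N)$ homotopic to the identity is a product of maps close to the identity. These are products of rotations in coordinate planes with continuous angles, hence of reflections in continuous unit vectors with at most two nonzero coordinates. The first paragraph applies to such vectors, which proves the second assertion.

For general $\sigma$, a small perturbation makes its component in $I_N$ nowhere zero. As $N>d+1$, a map $T\to\SO(N)$ homotopic to the identity then moves this component to the first coordinate axis. The two previous paragraphs complete the proof.
\end{proof}

\begin{lem}\label{lem:uniqueness}
Let $V=V_0\perp Ae$ with $V_0$ large and $q(e)=c$. Let $v\in V$ satisfy $q(v)=c$, and assume that $u=1+c(v\cdot e)$ is positive. Then there is $\gamma\in\Or(V)$ with $\gamma v=e$, arbitrarily close on $T$ to $r_er_{v+e}$.
\end{lem}

\begin{proof}
Apply to $v$ a general real isometry of $I_N\perp Ae$ close to the identity. Since $N>d$, we may then assume that $v\neq\pm e$ at every complex point of $X$ and that $u$ is a nonzerodivisor. The component $v_0$ of $v$ in $V_0$ is now unimodular. Set $w=v+e=ue+v_0$. We have $q(w)=2cu$, $q(v_0)=cu(2-u)$ and $r_w(v)=-e$. The reflection $r_w$ has a pole along $u$, which we cancel with a reflection of $V_0$.

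By Proposition \ref{prop:squares}, there is $z_0\in I_N$ with $q(z_0)=2u$ whose first coordinate is a positive constant. Apply Proposition \ref{prop:SA} to $V_0$ and $\tau_0=u$. By Lemma \ref{lem:eichler}, there are $g_1,g_2\in\EO(V_0^h)$ with
\[g_1v_0=y+\tfrac12q(v_0)y',\qquad g_2z_0=y+uy'.\]
Hence $g_1^{-1}g_2z_0\equiv v_0$ modulo $u$. Choose $\delta\in\Or(V_0[1/\tau])$ congruent to $g_1^{-1}g_2$ modulo $\tau$ and close to the identity on $T$. Then $\delta\in\Or(V_0)$. The vector $z=\delta z_0$ satisfies $q(z)=2u$ and $z\equiv w$ modulo $u$.

Since $q(z-w)$ is divisible by $u^2$, we have $w\cdot z\equiv(1+c)u$ modulo $u^2$. For $x\in V$,
\[u\,(r_zr_wx-x)=-c(x\cdot w)w-(x\cdot z)z+c\,\frac{w\cdot z}u\,(x\cdot w)z.\]
Modulo $u$, the right-hand side is $(-c-1+c(1+c))(x\cdot w)w=0$. Therefore $r_zr_w\in\Or(V)$.

The map $r_{z_0}\colon T\to\Or(N)$ is homotopic to a constant. Approximate it by $\beta\in\Or_N(A)$, using Lemma \ref{lem:existence}, and take $\gamma=r_e\beta r_zr_w$. Both $\beta$ and $r_z$ fix $e$, so $\gamma v=e$. Finally, $\beta r_z$ is close to the identity on $T$.
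\end{proof}

\begin{theo}\label{theo:cancel}
If $V$ is large and $V\perp I_1\simeq W\perp I_1$, then $V\simeq W$.
\end{theo}

\begin{proof}
Let $e$ be the basis vector of $I_1$ in $V\perp I_1$. We must show that every vector $v$ with $q(v)=1$ lies in the orbit of $e$. The fibres of $\{q=1\}\to T$ have the homotopy type of spheres of dimension $\geq N$, so $v$ and $e$ are homotopic as sections. By Lemma \ref{lem:existence}, there are algebraic vectors $e=v_0,v_1,\dots,v_k=v$ of norm $1$ with $v_j\cdot v_{j+1}$ positive. If $v_j$ lies in the orbit of $e$, then its orthogonal complement is large, and Lemma \ref{lem:uniqueness} shows that $v_{j+1}$ lies in the same orbit.
\end{proof}

\subsection{A splitting theorem}

\begin{prop}\label{prop:large}
Let $X$ be smooth. A space $V$ with $\rk V\geq\nu(d)$ and $p(V)\geq\nu(d)$ is large.
\end{prop}

\begin{proof}
Set $m=N+2^{d+1}(8d+4)$ and $\nu_0=(d+1)m+d$. Since $\nu(d)\geq\nu_0+N$, it suffices to show that $V$ represents $1$ when $\rk V\geq\nu_0$ and $p(V)\geq\nu_0$. We may assume that $X$ is connected. By (EL) and Proposition \ref{prop:split}, the space $V$ contains $\Hb$ over every nonreal quotient of $A$. This settles the case $T=\emptyset$. So let $T$ be nonempty, let $K$ be the fraction field of $A$, and let $S$ be the localisation of $A$ at the positive elements.

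The bundle $V_T$ has $(d+1)m$ orthonormal continuous sections. We approximate them and orthogonalise. This shows that $V\otimes S$ contains $P_0\perp\dots\perp P_d$, where each $P_j$ is diagonal of rank $m$ with positive entries.

We claim that $P_j\otimes K$ contains $I_N$. The form $P_j\perp(-I_m)$ is torsion over $K$. By (EL), there is thus a decomposition $I_m=\varphi\perp\varphi'$ over $K$, where $\varphi$ is a subform of $P_j\otimes K$ and $\dim\varphi'\leq2^{d+1}$. A diagonal entry $a$ of $\varphi'$ is a sum of squares. Corollary \ref{cor:level} for $K(\sqrt{-a})$ shows that $a$ is a quotient of two elements of $\Sigma_{4d+3}(K)$, hence lies in $\Sigma_{8d+4}(K)$. So $\varphi'$ embeds in $I_{m-N}$, and $\varphi$ contains $I_N$ by Witt cancellation.

By (PP) and Witt cancellation, $P_j$ contains $I_N$ over the semilocal ring of $X$ at any finite set of real points. Clearing denominators, we find $w_j\in A$, nonzero at these points, and $N$ orthogonal vectors of $P_j$ of norm $w_j^2$. We choose $w_0,\dots,w_d$ in turn so that the Zariski closure of the set of their common real zeros drops in dimension at each step. Then $h=\sum w_j^2$ is positive. Adding up the vectors found in the $P_j$, we obtain $N$ orthogonal vectors of norm $h$ in $V\otimes S$.

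There is therefore a positive $\tau_0\in A$ such that the scaled space $h^{-1}V$ contains $I_N$ over $A[1/\tau_0]$. It has the same isometries as $V$. Since $h\in\Sigma_L(A)$, there is $x\in V[1/\tau_0]$ with $q(x)=1$. Apply Proposition \ref{prop:SA} to $h^{-1}V$. As $V/\tau V$ contains $\Hb$, there is $x'\in V^h$ with $q(x')=1$. By Lemma \ref{lem:eichler}, some element of $\EO(h^{-1}V^\sharp)$ sends $x$ to $x'$. If $\gamma\in\Or(V[1/\tau])$ is close enough to it, then $\gamma x$ lies in $V^h$, hence in $V$.
\end{proof}

\subsection{The Oka principle}

\begin{theo}\label{theo:oka}
Let $X$ be smooth. Let $U$ and $V$ be spaces with $\rk V-\rk U\geq\nu(d)$ and $p(V)-p(U)\geq\nu(d)$.
\begin{enumerate}
\item Algebraic isometric embeddings $U\to V$ are dense among continuous isometric embeddings $U_T\to V_T$.
\item Two algebraic isometric embeddings that are homotopic through continuous isometric embeddings lie in the same orbit of $\Or(V)$.
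\end{enumerate}
\end{theo}

\begin{proof}
We prove (1) together with the following local statement.
\begin{itemize}
\item[$(2')$] Let $\Omega$ be a neighbourhood of the identity in $\Or(V_T)$. Every continuous embedding has a neighbourhood in which any two algebraic embeddings differ by an element of $\Or(V)$ that lies in $\Omega$.
\end{itemize}
Statement (2) follows from (1) and $(2')$ by covering a path with such neighbourhoods.

Suppose first that $U=\langle c_1,\dots,c_k\rangle$ with $c_j=\pm1$. An embedding is then a family of $k$ orthogonal vectors of norms $c_j$. By Proposition \ref{prop:large}, the orthogonal complement in $V$ of any orthogonal algebraic vectors of norms $c_1,\dots,c_j$ is large, for $0\leq j\leq k$.

For (1), assume that the first $j$ vectors have been approximated. Project the next continuous vector to their complement, rescale it to norm $c_{j+1}$, and apply Lemma \ref{lem:existence} in this complement.

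For $(2')$, let $(v_l)$ and $(v'_l)$ be algebraic families close to the given one, with $v_l=v'_l$ for $l\leq j$. Apply Lemma \ref{lem:uniqueness} to $v=v_{j+1}$ and $e=v'_{j+1}$, in the complement of these $j$ vectors. We obtain an isometry that fixes them and sends $v$ to $e$. It is close to $r_er_{v+e}$, which tends to the identity as the two families approach the given one. After $k$ steps the families agree.

In general, choose $U'$ with $U\perp U'\simeq J_k$. This is possible because $U\perp(-U)$ is hyperbolic. An embedding $\iota\colon U\to V$ gives an embedding $\iota\perp\mathrm{id}\colon J_k\to V\perp U'$, and an isometry of $V\perp U'$ that fixes $U'$ pointwise preserves $V$. This proves $(2')$ for all pairs $(U,V)$. For (1), let $\iota$ be a continuous embedding and approximate $\iota\perp\mathrm{id}$ by an algebraic embedding $\phi$. The restriction of $\phi$ to $U'$ is close to the inclusion. By $(2')$ for the pair $(U',V\perp U')$, we may compose $\phi$ with an isometry close to the identity so that this restriction equals the inclusion. Then $\phi$ maps $U$ into $V$ and approximates $\iota$.
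\end{proof}

\begin{exe}\label{exe:optimal}
Let $d\geq1$. Let $X$ be the open subset of the sphere $x_0^2+\dots+x_d^2=1$ on which $u_j=2+x_j$ is invertible for $1\leq j\leq d$. Its real locus is the whole real sphere. The space $V=\langle1,-u_1\rangle\otimes\dots\otimes\langle1,-u_d\rangle$ is a sum of $2^{d-1}$ hyperbolic planes over $T$. The $u_j$ form a system of parameters at a complex point of the sphere, so $V$ is anisotropic over the function field by Springer's theorem. Taking $U=\Hb$, we see that Theorem \ref{theo:oka} fails with $2^{d-1}-1$ in place of $\nu(d)$.
\end{exe}

\subsection{Definite spaces}
Taking a maximal negative definite subbundle of $V_T$ defines the \emph{negative part} homomorphism $\GW(X)\to\KO(T)$.

\begin{theo}\label{theo:definite}
Let $X$ be smooth and let $\alpha\in\GW(X)$ have rank $n\geq\nu(d)$. Then $\alpha$ is the class of a positive definite space if and only if its negative part vanishes. In this case, the choice of one such space $V$ determines a bijection between $\Coker\theta$ and the set of isometry classes of spaces of class $\alpha$.
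\end{theo}

\begin{proof}
The condition is clearly necessary. If it holds, write $\alpha=[V_1]-[J_k]$, with $k$ so large that the negative part of $V_1$ is a trivial bundle. The positive part has rank $n+k\geq d+k$, so it contains a trivial subbundle of rank $k$. Thus $J_k$ embeds continuously in $V_1$, hence algebraically by Theorem \ref{theo:oka}. The complement $V$ is positive definite of class $\alpha$.

The spaces of class $\alpha$ are exactly the complements of the embeddings $\phi\colon J_k\to V\perp J_k$, for varying $k$. Continuous embeddings are the sections of a bundle on $T$ with fibre
\[\Or(n+k,k)/\Or(n)\simeq\bigl(\Or(n+k)/\Or(n)\bigr)\times\Or(k).\]
The first factor is $d$-connected. The homotopy class of an embedding is therefore determined by the class in $[T,\Or(k)]$ of its negative block, and every class occurs. Let $\theta(\phi)\in\KO^{-1}(T)$ be the stable class of this block.

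An isometry $g$ of $V\perp J_k$ has a class $\theta(g)$ defined in the same way, and $\theta(g\phi)=\theta(g)+\theta(\phi)$. The space $V\perp J_k$ contains $J_k$ and is an orthogonal summand of some $J_l$. So the classes $\theta(g)$, for varying $k$, form exactly the image of $\theta$. Two embeddings with the same $k$ have isometric complements if and only if they differ by an isometry. Hence the class of $\theta(\phi)$ in $\Coker\theta$ depends only on the complement of $\phi$. The resulting map is surjective by Theorem \ref{theo:oka} (1). If two embeddings have the same class in $\Coker\theta$, they become homotopic after we increase $k$ and compose one of them with an isometry. So the map is injective by Theorem \ref{theo:oka} (2).
\end{proof}

\begin{exe}\label{exe:surface}
The determinant gives a surjection $\KO^{-1}(T)\to\Hr^0(T,\Zb/2)$. It sends $\theta(g)$ to the sign of the spinor norm of $g$, as one checks on reflections at each real point. The spinor norm is a class in $\Hr^1_\et(X,\Zb/2)$. Therefore $\Coker\theta$ surjects onto the cokernel of the evaluation map
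\[\Hr^1_\et(X,\Zb/2)\to\Hr^0(T,\Zb/2),\]
which controls the image of the signature for surfaces \cite[\S5.3]{Ler}. For the surface $x^2+y^2+(z^2-1)(z^2-4)=0$, the real locus consists of two spheres and $X(\Cb)$ is simply connected, so this cokernel is $\Zb/2$. In every rank $n\geq\nu(2)$, this surface thus carries a positive definite space that has the class of $I_n$ in $\GW(X)$ but has no orthonormal basis.
\end{exe}

\end{document}
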